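# Scott's direction problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and all sufficiently large $n$, we show that the minimum number of directions determined by $n$ points spanning $\mathbb R^d$ is exactly $2(d-1)\lfloor n/2\rfloor-d(d-2)$. We also prove the Blokhuis–Seress conjecture for large $n$, and the lower bound $(d-1)(n-1)/2+d$ for all $n$.

## 1. Introduction

For a finite set $P\subset\mathbb R^d$, let $\mathcal D(P)$ be the set of directions of the lines spanned by $P$, and let $D(P)=|\mathcal D(P)|$. All spans are affine. In 1970 Scott [15] asked for the minimum of $D(P)$ over $n$-point sets spanning the plane or three-space. The best previous results are as follows.

- For $d=2$, Ungar [18] proved that the minimum is $2\lfloor n/2\rfloor$.
- For $d=3$, Pach, Pinchasi and Sharir [12] proved the sharp bound $2n-5$ for odd $n$, and the bound $2n-7$ for even $n$.
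- For sets with no three collinear points, they proved $2n-3$ in $\mathbb R^3$ [11] and $3n-O(1)$ in $\mathbb R^4$ [12].
- For general $d$, Alon and Pinchasi [1] proved $D(P)\ge dn/48$.

Put
$$F(d,n)=(d-1)n-d(d-2).$$
Blokhuis and Seress [2] conjectured that $D(P)\ge F(d,n)$ when $P$ spans $\mathbb R^d$ and has no three collinear points; see also [11, 12].

**Theorem 1.** For $d\ge3$ and $n\ge n_0(d)$, the minimum of $D(P)$ over $n$-point sets spanning $\mathbb R^d$ is
$$2(d-1)\lfloor n/2\rfloor-d(d-2).$$

**Theorem 2.** If $n\ge n_0(d)$ points span $\mathbb R^d$ and no three are collinear, they determine at least $F(d,n)$ directions. This is sharp for even $n$.

**Theorem 3.** Any $n$ points spanning $\mathbb R^d$ determine at least $(d-1)(n-1)/2+d$ directions.

Theorem 1 is new for every $d\ge4$, and for $d=3$ with $n$ even. We do not compute $n_0(d)$, and we do not settle the exact problem below this threshold.

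**The construction.** The extremal examples are known. Note that
$$F(d,n)=F(d-1,n-2)+n-1.\tag{1}$$
Let $n\ge2d$ be even. Start with a regular $(n-2d+4)$-gon centred at the origin, and add the pairs $\pm e_3,\dots,\pm e_d$ in turn. Adding a pair to a symmetric set of $k$ points creates $k+1$ directions. By (1), the result has $F(d,n)$ directions, and no three of its points are collinear. Adding the origin creates no new direction. So only the lower bounds need proof.

**Method.** Lund, Purdy and Smith [10] handle a distinguished class of points by projecting from a well-chosen point, applying planar theorems, and inducting on the dimension. We take the distinguished points to be the directions, regarded as points at infinity. Lemma 6 is the resulting projection step. Their three-dimensional Beck–Erdős theorem then drives the structural argument that tells us where to project from.

The normalization in Lemma 5 is of the kind used in the design-matrix method; see Kroeker and Lund [8]. The reduction to few parallel lines has an analogue in Conlon and Lim's work on difference sets [3].

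## 2. Tools

A *homothety* is a map $x\mapsto\lambda x+b$ with ratio $\lambda\neq0$. A spanned line is *ordinary* if it contains exactly two points. We use the following results.

**(T1) Szemerédi–Trotter [16].** Given $N$ points in real space, $O(N^2/k^3+N/k)$ lines contain at least $k\ge2$ of them. The same holds with points and lines exchanged. By dyadic summation, $O(N^2/B+NK)$ pairs lie on lines containing between $B$ and $K$ points.

**(T2) Lund–Purdy–Smith [10].** If at most $n-k$ of $n$ points in $\mathbb R^3$ lie on any plane or pair of skew lines, they span $\Omega(nk^2)$ planes. By generic projection, this also holds in $\mathbb R^d$.

**(T3) Elekes [4]; see also [13, Theorem 2.3].** Let $A,B\subset\mathbb R^k$ have size $O(N)$. Suppose that $\Omega(N)$ homotheties each map $\Omega(N)$ points of $A$ into $B$. Then $\Omega(N)$ of them have the same ratio, or $\Omega(N)$ of them agree at one point.

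The cited result is the case $k=1$. For larger $k$, apply it to the maps $t\mapsto\lambda t+\mu(b)$, where $\mu$ is a generic linear functional. Three homotheties with distinct ratios agree at a point exactly when these induced maps do.

**(T4) Grynkiewicz–Serra [6, Theorem 1.3].** Let $A,B\subset\mathbb R^2$ satisfy $|A|\ge\binom s2|B|+s$ and $|B|\ge(2s+4)/3$. If $|A+B|<|A|+s(|B|-1)$, then $A$ lies on fewer than $s$ parallel lines.

**(T5) The $3k-4$ theorem [9; 5, Chapter 7].** Let $A,B\subset\mathbb R$ satisfy $|A+B|=|A|+|B|-1+r$, where $r\le\min(|A|,|B|)-3$. Then $A$ and $B$ lie in arithmetic progressions with the same difference, of lengths at most $|A|+r$ and $|B|+r$. (Ruzsa's inequality [14] reduces the real case to the integers.)

**(T6) Standard additive combinatorics [17].** Let $A,B\subset\mathbb R^k$ have size $\Theta(N)$.

- If $\Omega(N^2)$ pairs in $A\times B$ have only $O(N)$ differences, then some $A'\subset A$ of size $\Omega(N)$ has $|A'+A'|=O(N)$ (Balog–Szemerédi–Gowers and Plünnecke–Ruzsa).
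- If $|A+A|=O(N)$, then $|A+A+A|=O(N)$. Moreover, $A$ lies in a translate of a progression $\Gamma=\{\sum_{i=1}^r n_ig_i:|n_i|\le N_i\}$ with $r=O(1)$ and $|\Gamma|=O(N)$ (Freiman).

### Directions as homotheties

Let $H\subset H'$ be flats with $\dim H'=\dim H+1$, and write $H'=H\times\mathbb R$. For $p=(y,h)$ with $h\ne0$, define
$$g_p(q)=(q-y)/h\qquad(q\in H).$$
The line $pq$ has direction $(g_p(q),-1)$. Thus the directions joining $T\subset H'\setminus H$ to $Q\subset H$ correspond to the points of $\bigcup_{p\in T}g_p(Q)$. Different flats $H'$ give disjoint sets of directions.

Distinct points give distinct maps. Maps with the same ratio come from points at the same height, and maps agreeing at a point come from collinear points.

A homothety preserving a finite set of at least two points is the identity or the reflection in its centroid. This gives:

**(H)** If $|Q|\ge2$, at most two points $p\in H'\setminus H$ give the same set $g_p(Q)$. If two do, then $Q$ is symmetric about their midpoint.

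## 3. Projection inequalities

The first lemma is Ungar's theorem, together with information about equality that follows from his argument; compare Jamison [7].

**Lemma 4.** A noncollinear planar set $S$ of $n$ points has $D(S)\ge n-1$. If equality holds, in which case we call $S$ *critical*, then:

(a) there is a *centre* $c\in S$ such that every line through $c$ has equally many points on its two sides of $c$; in particular, $n$ is odd;

(b) every direction of $S$ is determined by at least two pairs.

*Proof.* Write $D=D(S)$. If $n-1$ points are collinear, then $D=n$, so assume otherwise.

Order $S$ by a rotating linear functional. In a full revolution the order undergoes $2D$ *moves*. Each move reverses disjoint blocks, namely the spanned lines of one direction. Any $D$ consecutive moves reverse each pair exactly once.

Consider two successive moves having a block that contains positions $p$ and $p+1$, and suppose they are fewer than $D$ moves apart. Let these blocks end at positions $p+r$ and $p+r'$. We claim:

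> If position $p+1$ lies in a block of an intermediate move, then at least $r+r'-1$ intermediate moves have a block to the right of $p$.

After the first move, no two of the points in positions $p+1,\dots,p+r$ can share an intermediate block. These positions therefore first enter blocks one at a time, from right to left. So at least $r-1$ moves with a block on the right precede the first use of position $p+1$. Symmetrically, at least $r'-1$ follow its last use. This proves the claim, and its mirror image holds on the left.

Suppose no point is the median of every order. Take $p=\lfloor n/2\rfloor$. Let the $i$th block crossing the barrier between $p$ and $p+1$ have $d_i$ positions on its shorter side, so that it carries $2d_i$ points across. Every point crosses at least twice per revolution, so $\sum d_i\ge n$.

Successive crossings are fewer than $D$ moves apart, since otherwise one block would carry at least $n-1$ points. Between them, position $p$ or $p+1$ must be used. By the claim they are at least $d_i+d_{i+1}$ moves apart. Summing gives $D\ge n$.

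Now suppose $c$ is always the median. The blocks containing $c$ are symmetric about it, which gives (a). Their radii $r_i$ sum to $n-1$ over a revolution. Successive such moves are fewer than $D$ apart, and both neighbours of $c$ must change between them. Hence at least $r_i+r_{i+1}-1$ intermediate moves have a block on the right, and at least as many have one on the left.

Thus $D\ge n-1$. At equality, every move not involving $c$ has a block on each side, which gives (b). ∎

**Lemma 5.** Let a finite set $S$ span $\mathbb R^s$ and carry nonnegative weights $\omega$. For $u\in\mathcal D(S)$, let $M_u$ be the largest weight of a spanned line of direction $u$. Then
$$\sum_u M_u\ge s\,\omega(S).$$
Suppose the weights are positive with total $1$, and equality holds. Choose affine coordinates with $\sum\omega(x)x=0$ and $\sum\omega(x)xx^{\mathsf T}=I$. Then, for every $u\in\mathcal D(S)$:

**(E1)** every line of direction $u$ meeting $S$ has its weighted centroid in $u^\perp$;

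**(E2)** every spanned line of direction $u$ has weight $M_u$.

*Proof.* By continuity and scaling, assume the weights are positive and normalized as stated. Represent directions by unit vectors. If a line $\ell$ has direction $u$ and centroid $c_\ell$, then
$$\sum_{\{x,y\}\subset\ell}\omega(x)\omega(y)|x-y|^2=\omega(\ell)\sum_{x\in\ell}\omega(x)\langle x-c_\ell,u\rangle^2 .$$
The sum of this over all lines of direction $u$ is at most $M_u\sum_{x\in S}\omega(x)\langle x,u\rangle^2=M_u$. Equality requires (E1) and (E2). Finally, the sum of the left side over all lines is $\sum\omega(x)|x|^2=s$. ∎

For a direction $v$, let $X=P/v$ be the projection of $P$ along $v$. Write $P_x$ for the fibre over $x$, and put $w(x)=|P_x|$. For $u\in\mathcal D(X)$, let $N_u\ge1$ be the number of directions of $P$ that project to $u$.

If $\ell$ is a spanned line of $X$ with direction $u$, then
$$N_u\ge w(x)+w(y)-1\quad\text{for distinct }x,y\in\ell\cap X,\tag2$$
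$$N_u\ge w(\ell)-2\quad\text{if some fibre over }\ell\text{ has at least two points}.\tag3$$
The first is the inequality $|A-B|\ge|A|+|B|-1$. The second is Lemma 4 in the plane over $\ell$.

**Lemma 6.** Let $P$ have $n$ points and span $\mathbb R^d$, $d\ge2$. Let $v\in\mathcal D(P)$, $X=P/v$ and $G=D(P)-D(X)$.

(a) $G\ge|X|$.

(b) $G\ge1+(d-1)(n-|X|)$.

(c) Suppose $w(a)=w(b)=2$ and all other fibres are singletons. Then $G\ge|X|+1$ if the line $ab$ has an even number of points of $X$. The same holds if some two parallel lines through $a$ and $b$ have different numbers of points of $X$.

*Proof.* We have $G=1+\sum_u(N_u-1)$. Write $|\ell|=|\ell\cap X|$.

(a) Fix $a$ with $w(a)\ge2$. Every spanned line $\ell\ni a$, of direction $u$, satisfies $N_u\ge|\ell|$. This follows from (3) if $w(\ell)\ge|\ell|+2$, and from Lemma 4(b) if $w(\ell)=|\ell|+1$. Now use $\sum_{\ell\ni a}(|\ell|-1)=|X|-1$.

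(b) Every spanned line satisfies $N_u-1\ge w(\ell)-|\ell|$. This is trivial if $w(\ell)=|\ell|$. Otherwise use (2) when $|\ell|=2$ and (3) when $|\ell|\ge3$. Apply Lemma 5 to the weights $w-1$.

(c) In the first case, the plane over $ab$ has an even number of points, so Lemma 4(a) improves one term in (a). In the second case, the counts from $a$ and from $b$ have the same total. So in some direction the line through $b$ has more points, and we use that line instead. ∎

**Proof of Theorem 3.** The case $d=1$ is trivial. For $d\ge2$, put $m=|X|$ and average (a) and (b). By induction,
$$D(P)\ge\frac{(d-2)(m-1)}2+d-1+\frac{m+1+(d-1)(n-m)}2=\frac{(d-1)(n-1)}2+d.\qquad∎$$

## 4. The exact bounds

We prove Theorems 1 and 2 by induction on $d$. Both hold for $d=2$, by Lemma 4. From now on, fix $d\ge3$ and assume them in smaller dimensions. In particular,
$$D(R)\ge(s-1)|R|-O_d(1)\quad\text{whenever }2\le s=\dim R<d.\tag4$$

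The following proposition is proved in Section 5.

**Proposition 7.** Let $P$ be a sufficiently large $n$-point set spanning $\mathbb R^d$, with $D(P)\le(d-1)n$. Then one of the following holds.

- **Type I.** For some direction $z$, all but at most two points of $P/z$ lie in a hyperplane of $\mathbb R^{d-1}$.
- **Type II.** $P$ is covered by $d-1$ planes through a spanned line.

If no three points of $P$ are collinear, then all but at most two points of $P$ lie in a hyperplane.

**Proof of Theorem 2.** We may assume that Proposition 7 applies, and that its hyperplane $H$ is spanned by $Q=P\cap H$. By (1) and induction, it suffices to find $n-1$ directions not parallel to $H$.

This is immediate if one point lies outside $H$. If two points $p,p'$ do, each gives $n-2$ directions to $Q$. Either these two sets differ, or by (H) the points lie on opposite sides of $H$. In the latter case $pp'$ gives a further direction, because no three points are collinear. ∎

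For Theorem 1 it suffices to treat even $n$: for odd $n$, delete a point while preserving the span. So let $n$ be even. We prove $D(P)\ge F(d,n)$ for both types.

### 4.1. Type I

By (1) and induction, it suffices to find $v$ with
$$|P/v|\ge n-2\quad\text{and}\quad D(P)\ge D(P/v)+n-1.$$
By Lemma 6(a), any direction determined by a single pair will do.

Regard $z$ as vertical and put $X=P/z$. If some direction of $X$ is determined by a single pair, then so is the direction of greatest slope above it. We may therefore assume that $X$ has no such direction.

Let $Y$ be the part of $X$ in the hyperplane. Our assumption forces exactly two points outside it, and they must determine the same directions to $Y$. Also $|Y|\ge2$, since $X$ is not collinear. By (H), we may write
$$X=Y\cup\{x,-x\},\qquad Y=-Y.$$

Choose a vertex $y$ of $\operatorname{conv}Y$. Replacing $y$ by $-y$ if necessary, we may assume one of the following:

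(α) $w(x)+w(y)\ne w(-x)+w(-y)$;

(β) $w(y)=w(-y)$.

Indeed, if (α) fails for both choices, then (β) holds.

Choose a linear functional $\xi$ with $\xi(x)=\xi(y)=1$ and $|\xi|<1$ on $X\setminus\{\pm x,\pm y\}$. The direction of $x-y$ is determined only by $\{x,y\}$ and $\{-y,-x\}$. Let $v$ be the direction of greatest slope above it.

Either one pair determines $v$, and we are done, or exactly two do. These are
$$\{\max P_x,\min P_y\}\quad\text{and}\quad\{\max P_{-y},\min P_{-x}\}.$$
Let $a,b$ be their images in $P'=P/v$. The functional $\xi$ descends to $P'$, with $\xi(a)=1$ and $\xi(b)=-1$.

By Lemma 6(c), we may assume that parallel lines through $a$ and $b$ always contain equally many points of $P'$. Taking the lines in the direction of the image of $z$ rules out (α). So (β) holds.

The same assumption shows that
$$\prod_{p\in P'\setminus ab}\frac{\eta(p-a)}{\eta(p-b)}$$
is independent of the linear functional $\eta$, wherever it is defined. Taking $\eta(a)=\eta(b)$ shows that it equals $1$. Hence an even number of points off $ab$ have $\eta$-value strictly between those of $a$ and $b$.

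Take $\eta$ to be a small perturbation of $\xi$ that increases vertically. The total number of points strictly between $a$ and $b$ is
$$\big(n-w(x)-w(-x)-w(y)-w(-y)\big)+(w(x)-1)+(w(-x)-1),$$
which is even by (β). So the open segment $ab$ contains an even number of points. Since $|\xi|\le1$ on $P'$, the line $ab$ has no points beyond $a$ and $b$. Lemma 6(c) finishes this case.

### 4.2. Type II

Put $e=d-1$. Call the common line the *spine* and the planes *pages*. Let the spine contain $a\ge2$ points, and let page $i$ contain $b_i\ge1$ further points. Since $P$ spans $\mathbb R^d$, we may take the spine to be a coordinate axis and the pages to be coordinate planes.

Let $B$ and $C$ be nonempty sets in different pages, each strictly on one side of the spine. We claim:

> At least $|B|+|C|-1$ directions join $B$ to $C$. If equality holds and $|C|\ge2$, then $B$ is collinear.

In their respective pages, write the points as $p=(x,h)$ and $q=(y,k)$, with $h,k>0$. The direction of $pq$ is encoded by $(h/k,(x-y)/h)$. Order these codes lexicographically. Likewise order $B$ by $(h,x)$ and $C$ by $(-k,-y)$. The code is strictly increasing in each argument, which proves the bound.

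At equality, the code of $p_sq_t$ depends only on $s+t$. Thus $p_{s+1}q_1\parallel p_sq_2$ for all $s$, and $B$ lies in the plane $p_1q_1q_2$. That plane meets the page of $B$ in at most a line. This proves the claim.

Write the number of directions joining the off-spine points of pages $i$ and $j$ as $b_i+b_j-2+x_{ij}$. Let $\Delta_i$ be the absolute difference between the numbers of points on the two sides of page $i$.

If page $j$ has points on both sides, apply the claim to each of these sides and the larger side of page $i$. The two sets of directions are disjoint, so $x_{ij}\ge\Delta_i$. If both pages are one-sided, the claim gives $x_{ij}\ge1$. It follows that $x_{ij}\ge0$ always, and $x_{ij}\ge1$ if $b_i$ or $b_j$ is odd.

Let $\kappa$ be the number of critical pages, the spine being included in each, and put $x=\sum_{i<j}x_{ij}$. Then
$$D(P)\ge1+\sum_i(a+b_i-1)-\kappa+\sum_{i<j}(b_i+b_j-2)+x=F(d,n)+x-\kappa.$$
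It remains to show $x\ge\kappa$. Let $\tau$ be the number of odd $b_i$. Since $n$ is even, $\tau\equiv a\pmod2$.

If $a$ is odd, then $\kappa\le e-\tau\le\tau(e-\tau)\le x$.

If $a$ is even, then $\kappa\le\tau$ and $x\ge\tau(e-1)/2$. This suffices unless $e=\tau=\kappa=2$.

In that last case each page has a centre, which is off the spine because $a$ is even. Pairing points across the centre gives $\Delta_i\ge a+1$. It also shows that the off-spine points of each page are not collinear: take the centre and the partners of two spine points. If either page is two-sided, then $x\ge3$. Otherwise the equality statement of the claim gives $x\ge2$.

This proves Theorem 1, given Proposition 7. ∎

## 5. Proof of Proposition 7

Suppose there is a sequence of counterexamples with $n\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. A line is *rich* if it contains $\Omega(n)$ points of $P$.

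Either some plane contains $n-o(n)$ points, or there is a fixed $\varepsilon>0$ such that
$$\text{every plane misses at least }\varepsilon n\text{ points of }P.\tag5$$

### 5.1. Almost all points lie in a plane

Let $Q=P\cap H$ have $m=n-o(n)$ points. We may assume that $Q$ spans the plane $H$. Partition $P\setminus H$ into classes according to the three-dimensional flats through $H$.

There are at least $d-2$ classes. Each contributes at least $m$ directions, and $D(Q)\ge m-1$. So there are exactly $d-2$ classes. For each class $T$, the rest of $P$ lies in a hyperplane containing $H$, and the set $U_T=\bigcup_{p\in T}g_p(Q)$ satisfies
$$|U_T|\le(d-1)n-(m-1)-(d-3)m=m+O(n-m).\tag6$$

Let $T$ be a largest class and put $t=|T|$. Then $|U_T|=m+O(t)$. If $t\le2$, all but at most two points lie in a hyperplane, and $P$ has Type I. Assume $t\ge3$.

**The plane $H$ contains a rich line.** Choose coordinates so that at least half of $T$ has positive height, and call this part $T^+$.

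Suppose first that $t$ is bounded. For distinct $p,p'\in T^+$, the homothety $g=g_p^{-1}g_{p'}$ has positive ratio and is not the identity. By (6), $|g(Q)\setminus Q|=O(1)$. Every orbit other than a fixed point is infinite, so $O(1)$ orbits cover $Q$. Each orbit is collinear, which gives a rich line.

Now suppose $t\to\infty$. Let $Q_0$ be the first $t$ points of $Q$ under a generic linear functional. For $p\in T^+$, the $m-t$ points of $g_p(Q\setminus Q_0)$ come after all of $g_p(Q_0)$. Thus $g_p(Q_0)$ lies among the first $O(t)$ points of $U_T$. By (T3), one of the following holds.

- There are $\Omega(t)$ maps with the same ratio. Then $|Q+B|\le m+O(|B|)$ for some $B$ of size $\Theta(t)=o(m)$. By (T4), $Q$ lies on $O(1)$ lines.
- There are $\Omega(t)$ maps agreeing at a point $o$. Each open ray from $o$ containing $k\ge1$ points of $Q$ then contributes at least $k+\Omega(t)$ points to $U_T$. Different rays contribute disjoint sets, so there are only $O(1)$ such rays.

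In both cases there is a rich line $\ell$.

Among the lines of $H$ parallel to $\ell$, let $\mathcal L$ consist of those containing the largest limiting proportion of $Q$. This is a bounded, nonempty family. By (6), whenever $p,p'$ belong to the same class, $g_p^{-1}g_{p'}$ permutes $\mathcal L$.

If $\mathcal L=\{\ell_0\}$, then $g_p(\ell_0)=g_{p'}(\ell_0)$. So each class lies in one plane through $\ell_0$, and $P$ has Type II.

If $|\mathcal L|\ge2$, project along $\ell$ and apply (H) to the image of $\mathcal L$. The image of $T$ has at most two points, so $P$ has Type I.

### 5.2. Under (5) there is a rich line

We first record a consequence of small doubling.

**Lemma 8.** Suppose $A\subset\mathbb R^k$, $|A|=m\to\infty$ and $|A+A|=O(m)$. Let $\rho_u$ be the largest number of points of $A$ on a line of direction $u$.

(a) For every fixed $B\ge2$, we have $\sum_{u:\rho_u\ge B}\rho_u=\Omega_B(m)$.

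(b) If $\max\rho_u=o(m)$, every point of $\mathbb R^k$ is joined to $A$ by $\Omega(m)$ distinct lines, uniformly in the point.

*Proof.* If a finite set $Z$ lies on a line of direction $u$, then
$$|A+Z|\ge|Z|\,|A/u|\ge|Z|m/\rho_u.\tag7$$

(a) Take $\Gamma$ from (T6). Since $|\Gamma+\Gamma|=O(m)$, (7) gives $\rho_u\ge c|\Gamma\cap\mathbb Ru|$ for a constant $c>0$.

Fix an integer $J\ge B/c$, and form $\Gamma_J$ by replacing each $N_i$ with $N_i/J$. Boundedly many translates of $\Gamma_J$ cover $\Gamma$, so $|\Gamma_J|=\Omega_B(m)$. The direction $u$ of any nonzero element of $\Gamma_J$ has $|\Gamma\cap\mathbb Ru|\ge J$, and hence $\rho_u\ge B$. The sum of $\rho_u$ over these directions is at least $c(|\Gamma_J|-1)$.

(b) By (7) and $|A+A+A|=O(m)$, every line contains $o(m)$ points of $A+A$.

Suppose at most $m/(4B)$ lines through $x$ cover $A\setminus\{x\}$, the $i$th containing $r_i$ of these points. The lines with $r_i\ge B$ contain at least $m/2$ points in total.

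Pick $a_i\in A$ on such a line. Each of the $m$ points of $a_i+A$ lies on a parallel line containing at least $r_i$ points of $A+A$. Summing over $i$, at least $m^2/4$ ordered pairs of $A+A$ lie on lines with at least $B$ points. By (T1), there are only $O(m^2/B)+o(m^2)$ such pairs. This is a contradiction for a large constant $B$. ∎

Assume (5), and suppose that every line contains $o(n)$ points. We derive a contradiction in three steps.

**Step 1: a large subset has small doubling.** By (T2), $P$ spans $\Omega(n^3)$ planes. At most $n$ of them share a line at infinity. By (T1), $O(n^2/j^3+n/j)$ lines at infinity contain at least $j$ points of $\mathcal D(P)$.

So, for a large constant $j$, there are $\Omega(n^3)$ spanned planes each parallel to fewer than $j$ directions of $P$. By Lemma 4, each contains at most $j$ points.

Choose an ordered triangle in each of these planes. There are only $O(n^2)$ possible triples of side directions, and triangles with the same triple are homothetic. By Cauchy–Schwarz, there are $\Omega(n^4)$ homothetic pairs of chosen triangles.

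Each side lies on a line with at most $j$ points, so each direction accounts for $O(n)$ sides. Hence there are $O(n^3)$ possible pairs of parallel first sides. Such a pair determines a homothety $g$, and it extends to at most
$$r(g)=|P\cap g^{-1}P|\le n$$
pairs of triangles. Therefore $\Omega(n^3)$ of these pairs have $r(g)=\Omega(n)$. Each $g$ arises from at most $n^2$ pairs, so $\Omega(n)$ distinct homotheties have $r(g)=\Omega(n)$.

Apply (T3). If $\Omega(n)$ of these maps agreed at a point, some other point would have $\Omega(n)$ distinct, collinear images in $P$. This is excluded.

So we can choose $\Theta(n)$ maps with a common ratio $\lambda$. Then $\Omega(n^2)$ pairs in $P\times\lambda P$ have $O(n)$ differences. By (T6), there is $A\subset P$ with $|A|=\Omega(n)$ and $|A+A|=O(n)$.

**Step 2: a projection with few fibres.** By Lemma 8(a), there is a direction $v$ whose largest fibre in $A$ has size $L\to\infty$. Put $m=n/L$, so that $m\to\infty$. Let $X=P/v$, with fibre sizes $w$.

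By (7), $|A/v|=O(m)$. So, for a small constant $0<c<1$, the set $R_0\subset X$ of fibres containing at least $cL$ points of $A$ has size $\Theta(m)$. Moreover,
$$|R_0+R_0|\le|A+A+A|/L=O(m).$$

If some line contains $\Omega(m)$ points of $R_0$, call it $\Lambda$. Otherwise put $\Lambda=\varnothing$. Every $x\in X\setminus\Lambda$ is joined to $R_0$ by $\Omega(m)$ lines. This is clear in the first case and is Lemma 8(b) in the second. By (2), there is a constant $C$ such that
$$w(x)\le CL\qquad(x\in X\setminus\Lambda).\tag8$$

Every direction joining $R_0$ to $X$ has $N_u\ge cL$. So there are $O(m)$ such directions and $O(m^2)$ such lines. By (T1), $|X\setminus\Lambda|=O(m)$.

If $\Lambda\ne\varnothing$, then (5) now gives a point outside $\Lambda$ of weight $\Omega(L)$. Applying (2) to the lines joining it to $X\cap\Lambda$ gives $|X\cap\Lambda|=O(m)$. In either case, $|X|=O(m)$.

**Step 3: too many directions.** For a constant $0<\tau\le c/2$, put
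$$\theta=\tau L,\qquad R=\{x\in X:w(x)\ge\theta\}\supset R_0.$$
For each $u\in\mathcal D(R)$, choose a line $\ell_u$ of direction $u$, spanned by $R$, that maximizes $\sum_{x\in\ell_u\cap R}(w(x)-\theta)$. Put $r_u=|\ell_u\cap R|\ge2$. We claim that
$$\sum_u(r_u-2)\ge\delta m\tag9$$
for a constant $\delta>0$ independent of $\tau$.

Suppose $\Lambda=\varnothing$. For $u\in\mathcal D(R_0)$, maximality and (8) give $CLr_u\ge(cL/2)\rho_u(R_0)$. Apply Lemma 8(a) to $R_0$ with $B=8C/c$.

Suppose $\Lambda\ne\varnothing$, and let $u$ be its direction. Either $\ell_u=\Lambda$, or (8) gives $CLr_u\ge(cL/2)|R_0\cap\Lambda|$. In both cases $r_u=\Omega(m)$. This proves (9).

We now choose $\tau$. Fix a large integer $J$ and put $\theta_i=(c/2)J^{-i}L$ for $0\le i\le J$. For some $i<J$, at most $|X|/J$ fibres have size in $[\theta_{i+1},\theta_i)$. Take $\theta=\theta_i$. Then
$$n-w(R)\le2\theta|X|/J\le\eta\tau n,$$
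where $J$ is chosen so that $\eta<\min(\varepsilon,\delta/d)$.

By (5), $s=\dim R$ is at least $2$. Thus (4) gives $2D(R)\ge s|R|-O(1)$. Also $D(R)=o(n)$, by (2). Let $P_R$ be the part of $P$ over $R$. By (3), Lemma 5 and (9),
$$\begin{aligned}
D(P_R)&\ge\sum_u\big(w(\ell_u\cap R)-2\big)\\
&\ge s\big(w(R)-\theta|R|\big)+\theta\big(2D(R)+\delta m\big)-2D(R)\\
&\ge s\,w(R)+\delta\tau n-o(n).
\end{aligned}$$

The set $P_R$ has dimension $s+1$. Add $d-1-s$ points of $P$, each increasing the dimension. Each adds at least $w(R)$ directions. Hence
$$D(P)\ge(d-1)n+\big(\delta-(d-1)\eta\big)\tau n-o(n)>(d-1)n,$$
a contradiction.

So (5) implies that there is a rich line. Together with Section 5.1, this proves the last sentence of Proposition 7.

### 5.3. Reduction to boundedly many lines

Continue to assume (5), and let $\ell_0$ be rich. Every spanned plane through $\ell_0$ contributes $\Omega(n)$ directions of its own. So $O(1)$ such planes cover $P$.

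Any $\Omega(n)$ points outside $\ell_0$ therefore include $\Omega(n)$ points in one of these planes. Applying (T3) to their maps $g_p$ on $P\cap\ell_0$ shows that $\Omega(n)$ of them are collinear.

Using (5), we obtain three rich lines that are not all coplanar. Any two are coplanar, since two skew rich lines would give $\Omega(n^2)$ directions. So all three pass through one point $o$, possibly at infinity.

Each of the three lies in $O(1)$ planes covering $P$. Every point of $P$ off these lines lies in two distinct planes from these families. Thus $P$ is covered by $O(1)$ lines through $o$.

Suppose $o$ is finite. The rich covering lines contain $n-o(n)$ points. Let $k(\ell)\ge d-1$ be the number of spanned planes through a rich line $\ell$. Distinct planes through $o$ share at most one direction, so Lemma 4 gives
$$D(P)\ge\sum_{\ell\text{ rich}}k(\ell)\,|P\cap\ell|-O(1).$$
Hence $k(\ell)=d-1$ for every rich $\ell$, and $P$ has Type II.

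### 5.4. Boundedly many parallel lines

Finally, suppose $o$ is a direction $z$. Put $e=d-1$ and $X=P/z\subset\mathbb R^e$. We show that all but at most two points of $X$ lie in a hyperplane.

Label $X$. We may assume that its size and its pattern of affine dependence and parallelism are constant, and that each limit $\omega(x)=\lim w(x)/n$ exists. Let $S$ be the support of $\omega$. By (5), $s=\dim S\ge2$.

Let $M_u$ be the largest $\omega$-weight of a line of direction $u$ spanned by $X$. By (3), $N_u\ge nM_u-o(n)$, so
$$\sum_{u\in\mathcal D(X)}M_u\le e.$$
By Lemma 5, the directions of $S$ contribute at least $s$ to this sum. There are at least $e-s$ flats of dimension $s+1$ spanned by $S$ and a further point of $X$. Each contributes at least $1$, through the directions joining that point to $S$. So all these estimates are equalities.

If $s<e$, there are exactly $e-s$ such flats. Within each, all points of $X$ outside the span of $S$ determine the same directions to $S$. By (H), there are at most two of them. Omitting those of one flat leaves a set contained in a hyperplane, as required.

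Assume $s=e$, and normalize $S$ as in Lemma 5. In addition to (E1) and (E2), equality gives:

**(E3)** every direction joining $S$ to $X\setminus S$ belongs to $\mathcal D(S)$;

**(E4)** $N_u=nM_u+o(n)$ for every $u$.

We will often use this special case of (E1):

**(∗)** A point of $S$ that is alone on its line of direction $u\in\mathcal D(S)$ is orthogonal to $u$.

**A coloured path.** Order $S$ as $x_1,\dots,x_m$ by a generic linear functional $\xi$. Let $K$ be the cone generated by the *gaps* $x_{j+1}-x_j$.

Let $u$ span an extreme ray of $K$. If a sum of gaps lies on this ray, every summand does. Hence each line of direction $u$ meets $S$ in an interval of the order.

Put $p_j=\sum_{i>j}\omega(x_i)x_i$. It is nonzero, since $\xi(p_j)>0$. By (E1), $\langle p_j,u\rangle$ is positive if the $j$th gap is parallel to $u$, and zero otherwise. Since the extreme rays span $\mathbb R^e$, every gap lies on an extreme ray. These inner products also show that the extreme rays are linearly independent.

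Colour each gap by its direction. There are exactly $e$ colours. A *block* is a maximal monochromatic subpath. By independence, a maximal subpath using only two given colours is the whole intersection of $S$ with a plane parallel to them.

Every $x\in X\setminus S$ lies on the path. Indeed, by (E3), each $x-x_i$ lies in $K$ or $-K$. So if $\xi(x_j)<\xi(x)<\xi(x_{j+1})$, extremality forces $x\in[x_j,x_{j+1}]$. Such a $j$ exists for some generic $\xi$, because $\dim S\ge2$. Thus $x\in\operatorname{conv}S$, and then such a $j$ exists for every generic $\xi$.

**The case $e\ge3$.** If colours $u,u'$ are adjacent somewhere, then every $u$-block is adjacent to a $u'$-block. To see this, note that $S$ determines a third direction $u''$ in their plane. A $u$-block adjacent to no $u'$-block is a whole plane section. By (∗), all its points are orthogonal to $u'$ and $u''$. Then so is $u$, which is impossible.

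Let $u,u'$ be the colours of the first two blocks. The first block has only one neighbour, so $u$ is adjacent to no colour other than $u'$. Since there are at least three colours, $u'$ is adjacent to a third colour. The third block must have that colour.

The first two blocks therefore form a whole plane section. Let $y$ be their common point. By (∗), the other points of the first block are orthogonal to $u'$. If there were two of them, $y$ would also be orthogonal to $u'$. This contradicts (E1), because $y$ is an endpoint of the second block. The same argument applies with the blocks exchanged. So the section is a triangle.

Every direction of $S$ parallel to this triangle is determined by it, since otherwise (∗) would make its vertices collinear. So there are exactly three such directions.

By Lemma 4, every $u$-block lies in a triangular section with one $u$-gap and one $u'$-gap. Since $u$ is adjacent only to $u'$, each $u$-gap is the first or last gap of the path. No point of $X\setminus S$ lies inside such a gap, since by (E3) it would give a fourth direction.

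Thus $X\setminus\{x_1,x_m\}$ lies in a hyperplane parallel to the other $e-1$ colours.

**The case $e=2$.** The two colours are the directions of $S$ on either side of $\ker\xi$ in cyclic order.

Suppose a point of $S$ lies between two others on a line of direction $u$. Taking $\ker\xi$ just to either side of $u$ shows that it is alone in both neighbouring directions. By (∗), it is the origin.

Consequently, all spanned lines of $S$ are ordinary, except those through $0$ when $0\in S$. By (E1), each of these contains exactly one point on either side of $0$.

Let $\{x,y\}$ be an ordinary line of $S$. By (E2) and (E4),
$$|P_x-P_y|\le w(x)+w(y)+o(n).$$
By (T5), $P_x$ and $P_y$ fill all but $o(n)$ terms of progressions with the same difference. This difference is the least gap in either fibre. The ordinary lines form a connected graph on $S\setminus\{0\}$, so all these fibres have a common difference $\sigma$.

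The slopes over $\{x,y\}$ fill all but $o(n)$ terms of a progression of length $\Theta(n)$ and difference $\sigma/|x-y|$. By (E4), they include all but $o(n)$ of the slopes over this direction. Two progressions that almost coincide have the same difference. Hence **parallel ordinary segments of $S$ have equal length**.

Suppose $0\notin S$. The gaps then alternate between two vectors. If $m\ge5$, the points $x_1,x_3,x_5$ would be collinear. So $S$ is a triangle or a parallelogram.

Suppose $0\in S$. Then $0$ is always the median, the central block has three points, and all other blocks have two. The colouring is therefore symmetric under reversal of the path. As $\xi$ rotates, each move reverses all blocks of one colour, so points in symmetric positions remain in symmetric positions. They are thus opposite points on a line through $0$.

Choose $\xi$ so that the central block is a heaviest line through $0$, of weight $M$. If $m\ge7$, the two blocks two steps from the centre are parallel to it. By (E2), their total weight is $2M$. But they consist of two opposite pairs, so their weight is at most $2M-2\omega(0)$. This contradiction shows that $m=5$, and $S$ is a parallelogram with its centre.

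Finally, any point of $X\setminus S$ lies on a segment of $S$ and satisfies (E3). A triangle admits no such point, and a parallelogram admits only its centre. In every case, a line contains all but at most two points of $X$.

So $P$ has Type I. This completes the proof of Proposition 7, and hence of Theorems 1 and 2. ∎
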